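\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\Dom}{{\mathbb D}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\sL}{{\mathsf L}}
\newcommand{\vf}{{\bf f}}
\newcommand{\rmi}{{\mathrm i}}
\newcommand{\rmd}{{\mathrm d}}
\newcommand{\rme}{{\mathrm e}}
\newcommand{\Ord}{{\mathrm O}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sig}{sig}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Var}{Var}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
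\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Gaussian Nodal Statistics for Well Connected\\ Quantum Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the number of nodal domains of eigenfunctions on large quantum graphs with rationally independent bond lengths. Gnutzmann, Smilansky and Weber conjectured that its fluctuations are Gaussian when the graph is well connected. We prove this for complete graphs, and more generally for all graphs of linear minimum valency which contain a dense quasi-random spanning subgraph. The result is uniform in the bond lengths, all moments converge, and the variance is asymptotic to one quarter of the number of independent cycles. The proof treats the bonds at each vertex as a large star graph.
\end{abstract}

\section{Introduction}

Let $\nu_n$ be the number of nodal domains of the $n^{\rm th}$ eigenfunction of a quantum system. On an interval $\nu_n=n$, by Sturm's theorem. In general only Courant's inequality $\nu_n\leq n$ survives, and $\nu_n$ fluctuates irregularly. Blum, Gnutzmann and Smilansky \cite{BGS} proposed that for chaotic systems the statistics of these fluctuations are universal. This is hard to test rigorously, because $\nu_n$ depends on the signs of a single eigenfunction throughout the system.

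Quantum graphs \cite{KS} allow the question to be posed sharply. On a graph with $\beta$ independent cycles a generic $n^{\rm th}$ eigenfunction has $n-1+\sigma_n$ zeros, where the \emph{nodal surplus} $\sigma_n$ lies between $0$ and $\beta$ \cite{GSW,Be}. For large $n$ one has $\nu_n-n=\sigma_n-\beta$. Gnutzmann, Smilansky and Weber \cite{GSW} conjectured that the distribution of this quantity tends to a Gaussian for large well connected graphs with incommensurate lengths. Their evidence consisted of numerical experiments on complete graphs, a calculation for star graphs, and a random wave model in which the vertex values of an eigenfunction are assumed to be independent.

The surplus was later identified with a Morse index \cite{BW}, and expressed as a function on the secular surface of Barra and Gaspard \cite{BG,Ba}. Using this, Alon, Band and Berkolaiko \cite{ABB1} showed that it has a limiting distribution, symmetric about $\beta/2$, which is binomial if the cycles of the graph are disjoint. In \cite{ABB2} they stated a form of the conjecture with no connectivity hypothesis, including linear growth of the variance, and proved it for two further families, the mandarins and the stowers. These have at most two vertices of valency greater than one. The conjecture is reviewed in \cite{BGn}. For complete graphs and dense random graphs the evidence has, to our knowledge, remained numerical. The analogy with random matrices does not decide the matter: the nodal counts of the eigenvectors of a GOE matrix follow the semicircle law \cite{AMU}.

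Our starting point is the analysis of star graphs by Berkolaiko, Keating and Winn \cite{BKW}, which extends \cite{KMW}. They replaced spectral averages by integrals over independent phases $x_j$, and found that a large star is governed by the heavy-tailed sums $\sum\tan x_j$ and $\sum\sec^2x_j$. The second sum obeys a stable law of index $1/2$. It is dominated by a few resonant bonds, and for that reason stars are not quantum ergodic. Every vertex of a well connected graph is the centre of a large star, and the same two sums appear there, with complex phase shifts produced by the rest of the graph. We use the stable law of the second to show that the vertex values of eigenfunctions are delocalised. The reflection symmetry of the first then removes the leading correlation between the numbers of zeros on different bonds.

\subsection{Main results}

No definition of ``well connected'' is given in \cite{GSW}, where the examples are complete graphs. We adopt the following one. Fix $0<\delta\leq1/4$, and let $J$ be the $N\times N$ matrix of ones. A simple graph $\Gamma$ on $N$ vertices is \emph{$\delta$-well connected} if all its valencies are at least $\delta N$, and it has a spanning subgraph $\Gamma_0$ whose adjacency matrix satisfies, in operator norm,
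\begin{equation}\label{eq:wc}
\|A_0-pJ\|\leq N^{1-\delta}\qquad\mbox{for some }p\in[\delta,1].
\end{equation}
For large $N$ such a graph is connected. If it has $b$ bonds then $\beta=b-N+1$.

We impose Neumann (Kirchhoff) conditions at the vertices. An eigenfunction is \emph{generic} if its eigenvalue is simple and it vanishes at no vertex. When the lengths are linearly independent over $\Q$, generic eigenfunctions have density one, and the limits
\[
\Prob(\sigma=s):=\lim_{m\to\infty}\frac1m\#\{\mbox{generic }n\leq m:\ \sigma_n=s\}
\]
exist \cite{ABB1}. They define a random variable $\sigma$.

\begin{theorem}\label{thm:main}
Consider any sequence of $\delta$-well connected graphs with $N\to\infty$, each with arbitrary bond lengths which are linearly independent over $\Q$. Then for every $x\in\R$,
\[
\lim_{N\to\infty}\Prob\left(\frac{\sigma-\beta/2}{\sqrt{\beta/4}}\leq x\right)
=\frac1{\sqrt{2\pi}}\int_{-\infty}^x\rme^{-y^2/2}\rmd y.
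\]
All moments converge to those of the Gaussian. In particular $\Var\sigma\sim\beta/4$.
\end{theorem}

For the complete graph $\|A_0-J\|=1$. If bonds are chosen independently with a fixed probability $p>0$, then $\|A_0-pJ\|=\Ord(\sqrt N)$ with probability tending to one. Adding bonds preserves our hypothesis. We therefore have the following.

\begin{corollary}
The conclusion of theorem \ref{thm:main} holds for complete graphs, and for all but a vanishing proportion of the simple graphs on $N$ labelled vertices. It also holds, outside an event of vanishing probability, for an arbitrary simple graph to which each missing bond is added independently with a fixed positive probability.
\end{corollary}

\begin{remark}
The heuristic value of the variance in \cite{GSW} is $b/3$. In the random wave model this is made up of $b/4$ from signs and $b/12$ from the integer parts $\lfloor k_nL_e/\pi\rfloor$. The integer parts cancel from $\nu_n-n$ (lemma \ref{lem:count}), and the true value is asymptotic to $b/4$.
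\end{remark}

We make no claim about sparse graphs, which are included in the formulation of \cite{ABB2}.

In section \ref{sec:model} we write $\sigma$ in terms of a sum of $b$ signs. To compute its moments we need the correlation of $k$ typical signs to be ${\rm o}(N^{-k})$. Section \ref{sec:star} contains the estimates for stars. In section \ref{sec:smooth} we deduce a smoothness property which bounds the correlation by $N^{-k+\epsilon}$, and in section \ref{sec:large} an approximate symmetry which improves this to $N^{-k-c}$. The theorem is proved in section \ref{sec:proof}. Three technical lemmas are proved in the appendices.

\section{Quantum Graphs and the Nodal Surplus}\label{sec:model}

The bond $e$ is an interval of length $L_e$. Eigenfunctions solve $-\psi''=k_n^2\psi$ on the bonds and are continuous, and their outgoing derivatives sum to zero at each vertex. Let $\delta_u$ be the coordinate vector of the vertex $u$. For $e=\{u,v\}$ put $q_\pm=(\delta_u\pm\delta_v)/\sqrt2$ and
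\begin{equation}\label{eq:Me}
M_e(\kappa):=\tan(\kappa/2)\,q_+q_+^T-\cot(\kappa/2)\,q_-q_-^T.
\end{equation}
This matrix has entries $-\cot\kappa$ at $(u,u),(v,v)$ and $\csc\kappa$ at $(u,v),(v,u)$. It is odd in $\kappa$, and $M_e'(\kappa)\geq0$. If none of the phases $\kappa_e=k_nL_e$ is a multiple of $\pi$, the vertex values $f$ of an eigenfunction are characterised by $Mf=0$, where $M:=\sum_eM_e(\kappa_e)$. Define
\[
s_e:=\sgn(f_uf_v\sin\kappa_e),
\]
and let $\sig M=n_+-n_-$, where $n_\pm$ count the positive and negative eigenvalues of $M$.

\begin{lemma}\label{lem:count}
For a generic eigenfunction with all $\sin\kappa_e\neq0$,
\[
\sigma_n-\frac\beta2=-\frac12\Big(\sum_es_e+\sig M\Big).
\]
\end{lemma}
\begin{proof}
The bond $e$ carries $\lfloor\kappa_e/\pi\rfloor+(1-s_e)/2$ zeros, as in \cite{GSW}. The number $n-1$ is the Morse index of the form $\int(\psi'^2-k_n^2\psi^2)$. Its domain is the direct sum, orthogonal for the form, of the functions vanishing at the vertices and the continuous functions solving the equation on each bond. On the first summand the index is $\sum_e\lfloor\kappa_e/\pi\rfloor$. On the second the form is $-k_nf^TMf$, with index $n_+=(N-1+\sig M)/2$. Subtracting gives the result.
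\end{proof}

The phases of the eigenfunctions lie on the secular surface in the torus $(\R/2\pi{\mathbb Z})^b$. The law of $\sigma$ is that of the expression in lemma \ref{lem:count} under the Barra--Gaspard measure. This has density proportional to $\sum_eL_en_e$ on the surface, where $(n_e)$ is the unit normal. Non-generic points have measure zero, and at generic points $n_e>0$ is proportional to the squared amplitude on $e$. For these facts see \cite{BG,CdV} and \cite[section 3]{ABB1}.

Projection along a coordinate $\kappa_{e_0}$ is almost everywhere two-to-one, with Jacobian $n_{e_0}$. Hence the measure equals
\begin{equation}\label{eq:convex}
\sum_{e_0}\frac{L_{e_0}}{\sum_eL_e}\,\Prob_{e_0},
\end{equation}
where under $\Prob_{e_0}$ the phases $\kappa_e$, $e\neq e_0$, are independent and uniform, and $\kappa_{e_0}$ is one of the two roots of $\det M=0$, each chosen with probability $1/2$. (Compare \cite{ABB2}.) The measures $\Prob_{e_0}$ have the same null sets, so almost surely no $\sin\kappa_e$ vanishes. They do not involve the lengths, and it suffices to treat them uniformly in $e_0$.

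Throughout, $c$ and $C$ denote positive constants independent of $N$. An event is \emph{overwhelmingly likely} if it fails with probability $\Ord(N^{-D})$ for every $D$. We write $Y\prec Y'$, or $Y=\Ord_\prec(Y')$, if $|Y|\leq N^\epsilon Y'$ is overwhelmingly likely for every $\epsilon>0$; this includes deterministic $Y$. We fix a smooth function $0\leq\chi\leq1$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

Since we shall condition on some of the phases, we need a slightly wider class of matrices. Call
\begin{equation}\label{eq:H}
H=-\frac1N\sum_{e\in\Gamma_1}M_e(\kappa_e)-X
\end{equation}
\emph{admissible} if $\Gamma_1$ is a simple graph with valencies at least $\delta N/2$, its phases are independent and uniform, and $X$ is a fixed real symmetric matrix with at most $\delta N/4$ columns of norm greater than $1$. Put $G(w)=(H-w)^{-1}$, where $w=E+\rmi\eta$, and let
\[
\Dom_\epsilon:=\{w:\ |E|\leq1,\ N^{-1+\epsilon}\leq\eta\leq1\}.
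\]

As a function of $\rme^{\rmi\kappa}$, $M_e$ extends holomorphically to the unit disc, with non-negative imaginary part. Its value at the centre is $\rmi(\delta_u\delta_u^T+\delta_v\delta_v^T)$. Averaging a bounded holomorphic function of $G$ over $\kappa_e$ therefore replaces $M_e$ by this value, as in Lloyd's model \cite{Ll}. We then say that $e$ is \emph{open}. With all bonds open, $G$ becomes
\[
\bar G(w)=-(X+\rmi V+w)^{-1},
\]
where $V$ is the diagonal matrix of valencies in $\Gamma_1$, divided by $N$. We have $\|\bar G\|\leq2/\delta$. If $\|X\delta_x\|\leq1$ and $|w|\leq2$, then $\|\bar G\delta_x\|\geq1/4$, and so
\begin{equation}\label{eq:lower}
\Im\bar G_{xx}\geq(\delta/2)\|\bar G\delta_x\|^2\geq c.
\end{equation}

Let $U$ be a set of vertices, always of bounded size. Write $\Lambda_U(w)=-(G_{UU})^{-1}$ for the Schur complement of $w-H$ onto $U$. The \emph{extension} of $f\in\C^U$ is the vector $\vf\in\C^N$ which equals $f$ on $U$ and satisfies $(w-H)\vf=0$ off $U$. Then
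\begin{equation}\label{eq:energy}
\langle f,\Im\Lambda_U(w)f\rangle=\eta\|\vf\|^2.
\end{equation}

Now let $\cS$ be a set of $k$ bonds not containing $e_0$, and let $U$ be the set of ends of the bonds in $\cS\cup\{e_0\}$. Let $\Lambda:=\Lambda_U(0)$ for the graph with these $k+1$ bonds deleted and $X=0$. For a real symmetric matrix $Y$ on $U$ set
\begin{equation}\label{eq:Phi}
\Phi(Y):=\frac12\sum_\kappa\prod_{\{u,v\}\in\cS}\sgn(f_uf_v).
\end{equation}
The sum is over the (at most two) roots $\kappa$ of $\det(Y+M_{e_0}(\kappa)/N)$, and $f$ spans the corresponding kernel. In degenerate cases we put $\Phi=0$. With
\begin{equation}\label{eq:F}
F(B):=\E\,\Phi(\Lambda+B),
\end{equation}
the definition of $\Prob_{e_0}$ gives
\begin{equation}\label{eq:corr}
\E_{e_0}\prod_{e\in\cS}s_e=\E\left[F\Big(\frac1N\sum_{e\in\cS}M_e(\kappa_e)\Big)\prod_{e\in\cS}\sgn\sin\kappa_e\right].
\end{equation}

\section{The star of a vertex}\label{sec:star}

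In this section $H$ is admissible, and all estimates are uniform in $\Gamma_1$ and $X$. The key result is the following.

\begin{proposition}\label{prop:deloc}
For $0<\epsilon<1$ and $w\in\Dom_\epsilon$, it is overwhelmingly likely that $\Im\Lambda_U(w)\geq N^{-\epsilon}$.
\end{proposition}

In particular $|G_{xx}|\prec1$ on $\Dom_\epsilon$. The spectral measure of $H$ at $x$ therefore gives mass $\Ord_\prec(\eta)$ to every interval of length $\eta\geq1/N$ in $[-1,1]$. By dyadic summation, for $|E|\leq1/2$ and $\eta>0$,
\begin{equation}\label{eq:apriori}
|G_{xy}|\prec1+\frac1{N\eta},\qquad \|G\|_1\prec N+\frac1\eta,\qquad N\psi(x)^2\prec1.
\end{equation}
Here $\|\cdot\|_1$ is the trace norm, and $\psi$ is any unit eigenvector with eigenvalue in $[-1,1]$.

The entries of $H$ have Cauchy tails. Delocalisation for heavy-tailed matrices with independent entries was studied in \cite{BoG,ALY}. Those results do not apply here, since the diagonal of $H$ is as large as the rest and depends on it. We borrow from them the use of fractional moments. That resonances can force delocalisation is an idea of Aizenman and Warzel \cite{AW}.

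We begin with a concentration estimate, proved in appendix \ref{app:conc}.

\begin{lemma}\label{lem:conc}
Let $\varphi$ be holomorphic in the upper half-plane, with $|\varphi'(z)|\leq1$ for $|z|\leq N$. For any fixed set $\mathcal V$ of vertices and $w\in\Dom_\epsilon$,
\[
\frac1N\sum_{x\in\mathcal V}\big(\varphi(G_{xx})-\varphi(\bar G_{xx})\big)\prec(N\eta)^{-1/2}.
\]
\end{lemma}

Put $a=N^{-\epsilon/100}$, $h=(\log N)^{3/4}$ and
\[
\varphi_a(z):=\chi(a|z|)\min\{\sqrt{\Im z},\ \Im z/a\}.
\]
This function has Lipschitz constant $\Ord(1/a)$. We write $x\sim u$ for adjacency in $\Gamma_1$.

\begin{lemma}\label{lem:star}
Let $w\in\Dom_\epsilon$, and let $\mathcal A$ be the event that $\tr\Im G\leq3N/\delta$ and $\sum_{x\sim u}\varphi_a(G_{xx})\geq hN\sqrt a$ for every $u$. It is overwhelmingly likely that either $\mathcal A$ fails or $\Im\Lambda_U\geq3a$.
\end{lemma}
\begin{proof}
Let $K=a^{-2}$ and $\vartheta=N^{-\epsilon/4}=K^{-25/2}$. Index the bonds from $U$ to its complement by $j=(u_j,x_j)$, and put $y_j=-N\tan\kappa_j$. Call $j$ \emph{resonant} if $|y_j|\leq K$. On $[-K,K]$ the density of $y_j$ lies between $1/(2\pi N)$ and $1/(\pi N)$. It is thus overwhelmingly likely that at most $K^2$ bonds are resonant.

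Let $\kappa_j'=\kappa_j$ if $j$ is not resonant, and otherwise let $\kappa_j'$ be an independent phase conditioned to be non-resonant. Then $(\kappa_j')$ is independent of the set of resonant bonds and of their phases. We condition on $(\kappa_j')$ and on the phases of all other bonds. We may assume that $|\sin\kappa_j'|<N^{-1/2}$ for at most $N^{2/3}$ indices $j$.

Let $\mathcal B$ be the event that $\mathcal A$ holds, at most $K^2$ bonds are resonant, and $\Im\Lambda_U\geq3a$ fails. Let $S$ denote a set of indices together with resonant values of their phases, and let $\pi(S)$ be the probability of $\mathcal B$ given these values. We shall bound $\sup_S\pi(S)$.

Let $H^S$ be the matrix with these phases on $S$ and with $\kappa_j'$ for $j\notin S$. Let $G^S$ be the resolvent of its restriction to the complement of $U$, and write $G_j=G^S_{x_jx_j}$ and $g_j=\Im G_j$. Let $\Xi f$ be the part outside $U$ of the extension of $f$ for $H^S$. On $\mathcal B$, the difference between $G$ and $G^S$ (extended by zero) has rank $\Ord(K^2)$, and hence trace norm $\Ord(K^2/\eta)$. So $\pi(S)=0$ unless
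\begin{equation}\label{eq:AS}
\tr\Im G^S\leq CN,\qquad\sum_{j\notin S:\,u_j=u}\varphi_a(G_j)\geq\tfrac12hN\sqrt a\quad(u\in U).
\end{equation}
We assume \eqref{eq:AS}. Call a resonant $j\notin S$ a \emph{defect} if $|\sin\kappa_j'|<N^{-1/2}$, or $|y_j-G_j|<K^{-2}$, or
\begin{equation}\label{eq:defect}
|(\Xi f)_{x_j}|+\eta|\langle G^S\delta_{x_j},\Xi f\rangle|>\vartheta\sqrt\eta\,\|\Xi f\|\quad\mbox{for some }f.
\end{equation}
Call a pair of distinct resonant $j,l\notin S$ a defect if $x_j=x_l$ or $|G^S_{x_jx_l}|>\vartheta$.

The range of $\Xi$ has bounded dimension and $\eta\|G^S\|\leq1$. Summing squares over an orthonormal basis of that range shows that \eqref{eq:defect} holds for at most $C/(\vartheta^2\eta)\leq CN^{1-\epsilon/2}$ indices. Since $\sum_{x,y}|G^S_{xy}|^2=\eta^{-1}\tr\Im G^S$, at most $CN^{2-\epsilon/2}$ entries of $G^S$ exceed $\vartheta$. The expected number of defects is therefore at most
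\begin{equation}\label{eq:few}
C(KN^{-1/3}+K^{-2}+K^2N^{-\epsilon/2})\leq1/2.
\end{equation}

Suppose that there is no defect and that at most $K^2$ bonds are resonant. In what follows $j$ runs over the resonant indices outside $S$. Off $U$, the true extension of $f$ is
\[
\vf=\Xi f+\sum_jq_jG^S\delta_{x_j},\qquad q_j=\alpha_jf_{u_j}+\gamma_j\vf_{x_j}.
\]
Here $\gamma_j=(\cot\kappa_j'-\cot\kappa_j)/N=1/y_j+\Ord(N^{-1/2})$, and $\alpha_j=(\csc\kappa_j-\csc\kappa_j')/N=\pm1/y_j+\Ord(N^{-1/2})$. Let $m^2=\|f\|^2+\eta\|\Xi f\|^2$. Dividing the equation for $q_j$ by $\gamma_j$ gives
\[
(y_j-G_j)q_j=\pm f_{u_j}+\Ord(\vartheta m+K^2\vartheta\max_l|q_l|).
\]
Hence $\max|q_l|\leq2K^2m$, and the error term is $\Ord(K^4\vartheta m)$. We expand $\eta\|\vf\|^2$, using $\eta(G^S)^*G^S=\Im G^S$, the absence of defects, and $g_j|y_j-G_j|^{-2}\leq K^2$. The result is
\[
\eta\|\vf\|^2\geq\eta\|\Xi f\|^2+\sum_{u\in U}\Upsilon_u|f_u|^2-CK^8\vartheta m^2,
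\qquad\Upsilon_u:=\sum_{j:\,u_j=u}\frac{g_j}{|y_j-G_j|^2}.
\]
Since $CK^8\vartheta\leq a$, \eqref{eq:energy} gives $\Im\Lambda_U\geq3a$ provided that all $\Upsilon_u\geq4a$.

The sum $\Upsilon_u$ plays the part of $\sum\sec^2x_j$ in \cite{BKW}, and we estimate it by its Laplace transform, without any conditioning on defects. Let $\lambda=c_1h^2/a$. If $|G_j|\leq2/a$, the interval $|y-\Re G_j|\leq\sqrt{\lambda g_j}$ lies in $[-K,K]$, and on it $\lambda g_j|y-G_j|^{-2}\geq1/2$. By independence and \eqref{eq:AS},
\[
\E\,\rme^{-\lambda\Upsilon_u}\leq\exp(-ch\sqrt{\lambda a}).
\]
For small fixed $c_1$ this gives $\Prob(\Upsilon_u<4a)\leq\exp((4c_1-c\sqrt{c_1})h^2)\leq\rme^{-c'h^2}$.

If there is a defect, we condition on the one or two phases which define it, and add them to $S$. By a union bound and \eqref{eq:few},
\[
\pi(S)\leq|U|\rme^{-c'h^2}+\tfrac12\sup_{S'}\pi(S').
\]
Thus $\pi(\emptyset)\leq2|U|\rme^{-c'h^2}$, which is smaller than any negative power of $N$.
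\end{proof}

\begin{proof}[Proof of proposition \ref{prop:deloc}]
Write $\Lambda_x=-1/G_{xx}$. Fix $E$. We show, halving $\eta$ repeatedly, that $\min_x\Im\Lambda_x\geq2a$. This is trivial for $\eta\geq1$. Suppose that it holds at $E+2\rmi\eta$. Since $\eta^{-1}\Im\Lambda_x$ decreases with $\eta$, at $w=E+\rmi\eta$ we have $\Im\Lambda_x\geq a$. With $g_x=\Im G_{xx}=|G_{xx}|^2\Im\Lambda_x$, this gives
\begin{equation}\label{eq:boot}
|G_{xx}|\leq1/a,\qquad\sqrt{g_x}\geq\sqrt a\,|G_{xx}|.
\end{equation}

Fix $u$, write $[\,\cdot\,]=N^{-1}\sum_{x\sim u}$, and put $\zeta_x=1-\rmi G_{xx}$. By lemma \ref{lem:conc} and \eqref{eq:lower}, it is overwhelmingly likely that $\tr\Im G\leq3N/\delta$, $[g]\geq c$ and $|[\zeta\log\zeta]|\leq C$. We claim that then
\begin{equation}\label{eq:gain}
[\sqrt g]\geq c\sqrt a\log(1/a).
\end{equation}
We may suppose that $[\sqrt g]\leq a^{1/4}$. The terms with $g_x\leq a^{-1/4}$ then contribute at most $a^{1/8}$ to $[g]$, so $[g\log(1+g)]\geq c\log(1/a)$. As in the converse to Zygmund's $L\log L$ theorem \cite{Z}, we use
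\[
\Re(\zeta_x\log\zeta_x)\geq g_x\log(1+g_x)-\frac\pi2|G_{xx}|.
\]
It follows that $[|G_{xx}|]\geq c\log(1/a)$, and \eqref{eq:boot} gives \eqref{eq:gain}.

By \eqref{eq:boot}, $\varphi_a(G_{xx})\geq\sqrt{g_x}-a$. As $h={\rm o}(\log N)$, the event $\mathcal A$ holds. Lemma \ref{lem:star} gives $\Im\Lambda_x\geq3a$ for all $x$, and also $\Im\Lambda_U\geq3a$. There are $\Ord(\log N)$ steps, whose exceptional probabilities add.
\end{proof}

We turn to the analogue of $\sum\tan x_j$.

\begin{lemma}\label{lem:reflect}
Suppose that the rows of $X$ indexed by $U$ vanish, that $w\in\Dom_\epsilon$, and that $|w|\leq N^{-\epsilon}$. There are $c=c(\epsilon)>0$ and random variables $\Sigma_u$, $u\in U$, such that
\[
\Prob\big(\|\Lambda_U(w)-\diag(\Sigma_u)\|>N^{-c}\big)\leq N^{-c}.
\]
Their joint law is unchanged when any one $\Sigma_u$ is replaced by $-\overline{\Sigma_u}$. Moreover $\Prob(|\Sigma_u|>y)\leq Cy^{-1}\log N$ for $1\leq y\leq N$.
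\end{lemma}
\begin{proof}
The bonds inside $U$ add $\Ord(N^{-1/2})$ to $\Lambda_U$, with probability $1-\Ord(N^{-1/2})$, so we ignore them. Let $G^\circ$ be the resolvent of the model with $U$ and all bonds touching it deleted, and condition on the phases in that model. Index the bonds leaving $U$ by $j=(u_j,x_j)$. Write the matrix $(G^\circ_{x_jx_l})_{j,l}$ as $\diag(G_j)+O$, where $O$ has zero diagonal. Put
\[
\gamma_j=-\frac{\cot\kappa_j}N,\quad\alpha_j=\frac{\csc\kappa_j}N,\quad
a_j=\frac{\alpha_j}{1-\gamma_jG_j},\quad a_j'=\frac{\gamma_j}{1-\gamma_jG_j}.
\]
Off $U$ the extension of $f$ is $\sum_jq_jG^\circ\delta_{x_j}$, where $q_j=a_jf_{u_j}+a_j'(Oq)_j$. Substitution gives
\[
(\Lambda_Uf)_u=(w+\Sigma_u)f_u+\sum_{j:\,u_j=u}a_j(Oq)_j,
\]
where, with $\theta_j=\arctan(G_j/N)$,
\[
\Sigma_u:=\sum_{j:\,u_j=u}(\gamma_j+\alpha_ja_jG_j)=-\frac1N\sum_{j:\,u_j=u}\cot(\kappa_j+\theta_j).
\]
The angles $\kappa_j+\Re\theta_j$ are independent and uniform. Changing their signs at one vertex $u$ sends $\Sigma_u$ to $-\overline{\Sigma_u}$. Since $|\cot(\kappa_j+\theta_j)|\leq C|\csc(\kappa_j+\Re\theta_j)|$, the tail bound follows from Markov's inequality after truncating at $N^2$.

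We have $|a_j'|\leq|a_j|=|N\sin\kappa_j+G_j\cos\kappa_j|^{-1}$, so $\Prob(|a_j|>y)\leq C/(Ny)$. With probability $1-\Ord(1/N)$ all $|a_j|\leq N$. After truncation at $N$, the $|a_j|$ are independent with means $\Ord(\log N/N)$. Let $\tilde O_{jl}=|a_ja_l|^{1/2}O_{jl}$. Since $\E\|O\|_{\rm HS}^2\leq C\eta^{-1}\E\tr\Im G^\circ\leq CN/\eta$, we get
\[
\E\sum_j|a_j|\leq C\log N,\qquad\E\|\tilde O\|_{\rm HS}^2\leq C(\log N)^2/(N\eta).
\]
When $\|\tilde O\|\leq1/2$, a Neumann series for $(|a_j|^{-1/2}q_j)$ bounds the terms containing $O$ by $C\|\tilde O\|\,\|f\|\sum_j|a_j|$. Markov's inequality completes the proof.
\end{proof}

\section{Distribution of the matrix $\Lambda$}\label{sec:smooth}

We return to the function $F$ of \eqref{eq:F}. Although $\Phi$ is discontinuous, $F$ is smooth.

\begin{proposition}\label{prop:smooth}
Uniformly over Borel functions $\Phi$ with $|\Phi|\leq1$ and over $B$,
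\[
\E\,\Phi(\Lambda+B)=F_1(B)+\Ord(N^{-D})\qquad\mbox{for every }D,
\]
where $F_1$ is smooth and its derivatives of any fixed order are $\Ord_\prec(1)$.
\end{proposition}
\begin{proof}
We use Malliavin's method of integration by parts (see \cite{Nu}) on the torus of phases. The difficulty is that $\Lambda$ has poles. We shall construct a vector field which translates $\Lambda$, but whose coefficients have no such singularities.

\emph{A regularised projection.} Let $\sL$ consist of the rows of $H$ outside $U$. For $\vf\in\R^N$ and a vertex $x$, let $\tilde\vf$ be the extension at $w=\rmi\eta$ of the restriction of $\vf$ to $U\cup\{x\}$. Then $\|\vf-\tilde\vf\|\leq\|\vf\|+\eta^{-1}\|\sL\vf\|$. By \eqref{eq:energy} and proposition \ref{prop:deloc}, it is overwhelmingly likely that
\begin{equation}\label{eq:sobolev}
\vf_x^2\leq CN^\epsilon(\eta\|\vf\|^2+\eta^{-1}\|\sL\vf\|^2)
\end{equation}
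for all $\vf$, all $x$, and all dyadic $\eta\in[N^{-1+\epsilon},1]$. Put
\[
\mathcal L=\begin{pmatrix}0&\sL^T\\ \sL&0\end{pmatrix},\qquad P=(1+N^2\sL^T\sL)^{-1}.
\]
Let $(\vf,\vf')$ be a unit vector in the spectral subspace of $\mathcal L$ for $[-\eta,\eta]$, and extend $\vf'$ by zero on $U$. Then $\|\sL\vf\|\leq\eta$ and $\|\sL\vf'\|\leq\|H\vf'\|=\|\sL^T\vf'\|\leq\eta$. By \eqref{eq:sobolev}, the corresponding spectral projection has diagonal entries $\Ord(N^\epsilon\eta)$. Dyadic summation shows that all entries of $(\mathcal L-\rmi/N)^{-1}$ are $\Ord_\prec(1)$. The upper left block of this matrix is $\rmi NP$.

\emph{Tame functions.} Choose a smooth function $\omega$, supported in $\{|\sin\kappa|\geq1/2\}$, such that $\omega(\kappa+\pi)=-\omega(\kappa)$ and $\omega\cdot(\csc)'$ has mean $1/p$. For the undeleted bonds $e$ of $\Gamma_0$ put $\nabla_e=\omega(\kappa_e)\partial/\partial\kappa_e$. Call a function $\Psi$ \emph{tame of size $A$} if, for all fixed $j\geq0$ and $q<\infty$,
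\[
\|\nabla_{e_1}\cdots\nabla_{e_j}\Psi\|_{L^q}\prec AN^{-r},
\]
where $r$ is the number of distinct bonds among $e_1,\ldots,e_j$. Products of tame functions are tame, and their sizes multiply. Each $\nabla_e^j\mathcal L$, $j\geq1$, has boundedly many non-zero entries, all $\Ord(1/N)$, and mixed derivatives vanish. Differentiating the resolvent therefore shows that the entries of $P$ are tame of size $1/N$.

\emph{The vector field.} Define symmetric matrices $\Omega$ and $\tilde\Omega$ by
\[
\Omega_{xy}=\omega(\kappa_e)(\csc)'(\kappa_e),\qquad\tilde\Omega_{xy}=\omega(\kappa_e)\csc^2\kappa_e
\]
on the bonds $e=\{x,y\}$ just specified, and by zero elsewhere. Their entries are bounded and independent for distinct bonds, with means $1/p$ and $0$ respectively. By \eqref{eq:wc} and the usual $\sqrt N$ bound for centred matrices of this kind,
\begin{equation}\label{eq:Omega}
\|J-\Omega\|+\|\tilde\Omega\|\prec N^{1-\delta}.
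\end{equation}
For a symmetric matrix $Y$, let $Z=N\sum_eY_e\nabla_e$, where $Y_e=Y_{xy}$. Then $-ZH=Y-\mathcal EY$, where
\[
(\mathcal EY)_{xy}:=(1-\Omega_{xy})Y_{xy}-\delta_{xy}\sum_z\tilde\Omega_{xz}Y_{xz}.
\]
The operator $\cK Y:=P\,\mathcal E(PYP)\,P$ has matrix elements
\[
\cK_{ij,lm}=\sum_{x,y}P_{ix}P_{xl}(J-\Omega)_{xy}P_{my}P_{yj}-\sum_{x,y}P_{ix}P_{xj}P_{xl}\tilde\Omega_{xy}P_{my}.
\]
These are tame of size $N^{-2-\delta}$. Indeed, if all derivatives fall on entries of $P$, each sum is a bilinear form in two vectors whose norms have product $\Ord_\prec(N^{-3-r})$, and we apply \eqref{eq:Omega}. If a derivative falls on $\Omega$ or $\tilde\Omega$, only two terms of the sum survive, and each is $\Ord_\prec(N^{-4-(r-1)})$.

It follows that $\|\cK\|_{\rm HS}^2$ is tame of size $N^{-2\delta}$. The cut-offs $\chi_1=\chi(16\|\cK\|_{\rm HS}^2)$ and $\chi_2=\chi(8\|\cK\|_{\rm HS}^2)$ are tame of size $1$, and are overwhelmingly likely to equal $1$. We have $\chi_2=1$ on the support of $\chi_1$, and $\|\cK\|\leq1/2$ on the support of $\chi_2$. Given a symmetric $B$ supported on $U$, with $\|B\|\leq1$, take
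\[
Y=\chi_2\,PY_1P,\qquad Y_1=(1-\cK)^{-1}(PBP).
\]
The entries of $Y$ are tame of size $N^{-2}$. To see this, write $(1-\cK)^{-1}=\sum_{j<m}\cK^j+(1-\cK)^{-1}\cK^m$. The entries of $\cK^j(PBP)$ are tame of size $N^{-2-j\delta}$. Any given derivative of $\chi_2(1-\cK)^{-1}$ is bounded by a fixed power of $N$, so the remainder is negligible when $m$ is large.

Let $\Xi:\R^U\to\R^N$ be the extension operator at $w=0$, which exists almost surely. As $\sL\Xi=0$, we have $P\Xi=\Xi$. On the support of $\chi_1$, therefore,
\begin{equation}\label{eq:translate}
Z\Lambda=-\Xi^T(ZH)\Xi=\Xi^T(Y_1-\cK Y_1)\Xi=\Xi^TB\Xi=B.
\end{equation}

\emph{Integration by parts.} The adjoint of $Z$ is
\[
Z^*\Psi=-\sum_e\nabla_e\Psi_e-\sum_e\omega'(\kappa_e)\Psi_e,\qquad\Psi_e:=NY_e\Psi.
\]
We claim that it preserves tameness of size $1$. Let $\Psi$ have this property, so that each $\Psi_e$ is tame of size $1/N$. Apply a derivative $\nabla$ involving $r$ distinct bonds. The boundedly many terms in which $e$ is one of these bonds are $\Ord_\prec(N^{-r})$. The other $\Ord(N^2)$ terms of the first sum are each $\Ord_\prec(N^{-2-r})$.

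For the rest of the second sum, expand its $2q^{\rm th}$ moment into terms $\E\prod_{i=1}^{2q}\omega'(\kappa_{e_i})\nabla\Psi_{e_i}$. If exactly $m$ bonds occur only once in the product, integration by parts in their phases bounds the term by $\Ord_\prec(N^{-2q(r+1)-m})$. There are $\Ord(N^{2q+m})$ such terms. The moment is thus $\Ord_\prec(N^{-2qr})$, which proves the claim.

Let $\phi$ be smooth and compactly supported. Since $\Lambda$ is rational of bounded degree in each $\rme^{\rmi\kappa_e}$, the function $\phi(\Lambda)$ is smooth, with uniformly bounded variation, on almost every coordinate circle. We may therefore integrate by parts. If $Z_1,\ldots,Z_j$ correspond to $B_1,\ldots,B_j$, then \eqref{eq:translate} gives
\[
\big|\E[\chi_1(\partial_{B_1}\cdots\partial_{B_j}\phi)(\Lambda)]\big|=\big|\E[\phi(\Lambda)Z_j^*\cdots Z_1^*\chi_1]\big|\prec\sup|\phi|.
\]
So the law of $\Lambda$, weighted by $\chi_1$, has a smooth density whose derivatives are $\Ord_\prec(1)$ in $L^1$. We take $F_1(B)=\E[\chi_1\Phi(\Lambda+B)]$.
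\end{proof}

\section{The large graph limit}\label{sec:large}

In this section the bonds of $\cS\cup\{e_0\}$ are pairwise disjoint. We write $B=\sum_{e\in\cS}B_e$, where $B_e$ is real symmetric and supported on the two ends of $e$. Let $R=N^r$, where $r>0$ is a sufficiently small constant depending on $\delta$ and $k$.

\begin{proposition}\label{prop:even}
If $\|B\|\leq R$, then replacing any one $B_e$ by $-B_e$ changes $F(B)$ by $\Ord(R^{-1/4})$.
\end{proposition}

The proof uses two lemmas, established in appendices \ref{app:compare} and \ref{app:gauss}. The first exchanges some small entries of $H$ for a Gaussian matrix, a device which we take from \cite{ALY,ALM}. Put $\tau=\delta/2$. Let $W$ be a GOE matrix, with $\E W_{xy}^2=(1+\delta_{xy})/N$. Let $\Phi_R$ be the sum \eqref{eq:Phi} restricted to roots in
\[
I_R:=\{\kappa:\ |\sin\kappa|\geq1/(NR)\}.
\]
Let $B'$ be $R^{-20}$ times a random symmetric matrix on $U$ having a fixed smooth density supported in the unit ball.

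\begin{lemma}\label{lem:compare}
There are a number $t\asymp N^{\tau-1}$, a centred Gaussian variable $\xi$ with $\Var\xi\asymp t/N$, and a random pair $(\Gamma_1,X)$, with the following properties. The pair defines an admissible $H$. The rows of $X$ indexed by $U$ vanish, $\|X\|\leq N^{20}$, and at most $\delta N/8$ columns of $X$ have norm greater than $1/2$. If $\Lambda^{\rm g}$ is the matrix $\Lambda_U(0)$ for $H+\sqrt tW-\xi$, then
\[
F(B)=\E\,\Phi_R(\Lambda^{\rm g}+B+B')+\Ord(R^{-1/4}).
\]
Here $H$, $W$, $\xi$ and $B'$ are independent.
\end{lemma}

The second lemma says that the eigenvectors of this model are conditionally Gaussian on $U$. Let $\varrho$ be the density of $\xi$. For a matrix $A\geq0$ on $U$, put
\[
\theta_A(f):=f^TAf\prod_{\{u,v\}\in\cS}\sgn(f_uf_v),
\]
and let $\Theta_A(Q)$ be its mean for a centred Gaussian vector $f$ with covariance $Q$.

\begin{lemma}\label{lem:gauss}
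Fix $(\Gamma_1,X)$ as in lemma \ref{lem:compare}. There are $c=c(\delta)>0$ and a number $w_*$, depending only on this pair, with $\Im w_*\asymp|w_*|\asymp t$, such that the following holds. Let $\tilde B$ be real symmetric and supported on $U$, with $\|\tilde B\|\leq N$. Let $(\mu_j,\psi_j)$ be the eigenvalues and unit eigenvectors of $H-\tilde B+\sqrt tW$, and set
\[
T:=\E\Big[\frac1N\sum_j\varrho(\mu_j)\,\theta_A\big(\sqrt N\psi_j|_U\big)\,\Big|\,H\Big],\qquad
Q:=-\Im(\Lambda_U(w_*)+\tilde B)^{-1}.
\]
Outside an event of probability $\Ord(N^{-10})$ we have $T\prec\|A\|$ and, provided that $Q\geq N^{-c}$,
\[
T=\pi^{-1}\Theta_A(Q)+\Ord(N^{-c}\|A\|).
\]
\end{lemma}

\begin{proof}[Proof of proposition \ref{prop:even}]
Take $\tilde B=B+B'+M_{e_0}(\kappa)/N$ and $A=M_{e_0}'(\kappa)/N$. The matrix $\Lambda^{\rm g}+\tilde B$ is singular precisely when $\xi=\mu_j$ for some $j$. Also $\rmd\mu_j/\rmd\kappa=-\psi_j^TA\psi_j$. Changing variables from $\xi$ to $\kappa$ in lemma \ref{lem:compare} gives
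\begin{equation}\label{eq:area}
F(B)=\frac12\int_{I_R}\E\,T\,\rmd\kappa+\Ord(R^{-1/4}).
\end{equation}
On $I_R$ we have $\|\tilde B\|\leq CR$, and $\int_{I_R}\|A\|\rmd\kappa\leq CR$. Since always $|T|\leq CN^2\|A\|$, the exceptional event of lemma \ref{lem:gauss} is negligible.

Apply lemma \ref{lem:reflect} at $w_*$, and set
\[
Q^\sharp:=-\Im\big(\diag(\Sigma_u)+B+M_{e_0}(\kappa)/N\big)^{-1}.
\]
Let $\mathcal G$ be the event that $\Im\Sigma_u\geq1/R$ and $|\Sigma_u|\leq R^3$ for all $u\in U$. By lemma \ref{lem:reflect} and proposition \ref{prop:deloc}, it fails with probability $\Ord_\prec(R^{-3})$. On $\mathcal G$ we have $cR^{-7}\leq Q^\sharp\leq R$. Outside a further event of probability $N^{-c}$, the resolvent identity gives $\|Q-Q^\sharp\|\leq CR^{-18}$. Differentiating the Gaussian density with respect to its covariance then shows that
\[
|\Theta_A(Q)-\Theta_A(Q^\sharp)|\leq C\|A\|R^{-10}.
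\]
Off these events we use $T\prec\|A\|$. For small $r$, \eqref{eq:area} becomes
\begin{equation}\label{eq:limit}
F(B)=\frac1{2\pi}\int_{I_R}\E\big[1_{\mathcal G}\,\Theta_A(Q^\sharp)\big]\rmd\kappa+\Ord(R^{-1/4}).
\end{equation}

The matrix $Q^\sharp$ is block diagonal, with one block for each bond of $\cS\cup\{e_0\}$. Replace $B_e$ by $-B_e$, and at the same time replace $\Sigma_u$ by $-\overline{\Sigma_u}$ at the two ends of $e$. The corresponding block of the inverse is replaced by minus its complex conjugate. So $Q^\sharp$ and $\mathcal G$ are unchanged. By lemma \ref{lem:reflect} the law of $(\Sigma_u)$ is also unchanged. The integral in \eqref{eq:limit} is therefore even in $B_e$.
\end{proof}

\section{Proof of theorem \ref{thm:main}}\label{sec:proof}

\begin{proposition}\label{prop:signs}
Fix $k\geq1$. Uniformly over $e_0$ and sets $\cS$ of $k$ other bonds,
\[
\E_{e_0}\prod_{e\in\cS}s_e\prec N^{-k}.
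\]
If the bonds of $\cS\cup\{e_0\}$ are pairwise disjoint, the left side is $\Ord(N^{-k-c})$ for some $c=c(\delta,k)>0$.
\end{proposition}
\begin{proof}
Put $B_e=M_e(\kappa_e)/N$. Both $B_e$ and $\sin\kappa_e$ are odd in $\kappa_e$. In \eqref{eq:corr} we may therefore replace $F$ by
\[
F^{\rm odd}:=2^{-k}\sum_{\iota\in\{\pm1\}^{\cS}}F_1\Big(\sum_e\iota_eB_e\Big)\prod_e\iota_e,
\]
with error $\Ord(N^{-D})$. For each $e$ with $\|B_e\|\leq1$, write the difference in $B_e$ as the integral of a derivative. Proposition \ref{prop:smooth} gives
\begin{equation}\label{eq:odd}
F^{\rm odd}\prec\prod_{e\in\cS}\min\{1,\|B_e\|\}.
\end{equation}
The factors are independent, with means $\Ord(\log N/N)$. This proves the first statement.

In the disjoint case let $F_2$ be the odd part of $F_1$ in one of the $B_e$. By proposition \ref{prop:even}, $F_2=\Ord(R^{-1/4})$ for $\|B\|\leq R$. Taylor's theorem on cubes of side $\ell=R^{-1/(8k)}$ shows that its derivatives of order $j\leq k$ are
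\[
\Ord_\prec(\ell^{-j}R^{-1/4}+\ell^{2k-j})=\Ord_\prec(R^{-1/8})
\]
for $\|B\|\leq R/2$. On that set \eqref{eq:odd} improves by a factor $R^{-1/8}$. Since $\Prob(\|B_e\|>R/2)\leq C/(NR)$, the complement contributes $\Ord_\prec(N^{-k}/R)$.
\end{proof}

Let $Y=\sum_{e\neq e_0}s_e$. As $s_e^2=1$,
\[
Y^n=\sum_{\cS}a_n(\cS)\prod_{e\in\cS}s_e,
\]
where $a_n(\cS)$ counts the sequences of $n$ bonds in which exactly the bonds of $\cS$ occur an odd number of times. We have $b\asymp N^2$, and $a_n(\cS)\leq CN^{n-k}$ when $|\cS|=k$.

For $k\geq1$ there are $\Ord(N^{2k})$ sets $\cS$, and all but $\Ord(N^{2k-1})$ of them fall under the second part of proposition \ref{prop:signs}. Together they contribute $\Ord(N^{n-c})$ to $\E_{e_0}Y^n$. The empty set contributes $(n-1)!!\,b^{n/2}(1+{\rm o}(1))$ if $n$ is even, and nothing if $n$ is odd. Thus the moments of $Y/\sqrt b$ tend to those of the standard Gaussian, uniformly in $e_0$.

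It remains to discard $\sig M$ in lemma \ref{lem:count}. Deleting $e_0$ changes it by $\Ord(1)$, and turns $-M/N$ into an admissible matrix with $X=0$. By lemma \ref{lem:conc}, the Stieltjes transform of the eigenvalue distribution of that matrix, at fixed $w$, differs by ${\rm o}(1)$ in probability from $-N^{-1}\sum_x(\rmi V_{xx}+w)^{-1}$. Every subsequence therefore has a further subsequence along which the eigenvalue distribution converges in probability to a mixture of centred Cauchy laws, with widths in $[\delta/2,1]$. Such a law is symmetric and has no atom at $0$. Hence $N^{-1}\sig M\to0$ in probability and, being bounded, in every $L^q$.

Since $\beta/b\to1$, lemma \ref{lem:count} shows that the moments of $(\sigma-\beta/2)/\sqrt{\beta/4}$ under $\Prob_{e_0}$ tend to the Gaussian ones, uniformly in $e_0$. By \eqref{eq:convex} the same is true for any rationally independent lengths. The Gaussian law is determined by its moments, and the theorem follows. \hfill$\Box$

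\appendix
\section{Appendix: Proof of lemma \ref{lem:conc}}\label{app:conc}

Colour the bonds of $\Gamma_1$ with the colours $1,\ldots,\lceil1/\eta\rceil$, so that each vertex meets between $cN\eta$ and $CN\eta$ bonds of every colour. A random colouring achieves this, because $N\eta\geq N^\epsilon$. Reveal the phases one at a time, in decreasing order of colour. The conditional expectations of $\mathcal Z=\sum_{x\in\mathcal V}\varphi(G_{xx})$ form a martingale. Each is obtained by opening the unrevealed bonds.

Consider the step which reveals a bond $e=\{x,y\}$ of colour $j$. Let $G^\circ$, $G'$ and $G''$ be the current resolvents with $e$ deleted, open and revealed, respectively. The open bonds of lower colours ensure that $(G^\circ)^*G^\circ$ and $G^\circ(G^\circ)^*$ are at most $\Im G^\circ/\eta_e$, where $\eta_e=cj\eta$. Denote $2\times2$ blocks at $\{x,y\}$ by the subscript $e$, and put
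\[
Y=\Im G^\circ_e,\qquad T=(NM_e^{-1}-G^\circ_e)^{-1}.
\]
Then $G''-G^\circ=G^\circ TG^\circ$, and so
\[
\|G''-G^\circ\|_1^2\leq2\eta_e^{-2}\|Y^{1/2}TY^{1/2}\|_{\rm HS}^2=2\eta_e^{-2}\tr(Y\Im T).
\]
Here we used $\Im T=T^*YT$. The inverse of $Y^{1/2}TY^{1/2}$ has imaginary part $-1$, so the martingale increment is at most $C/\eta$.

The average of $T$ over $\kappa_e$ is $(-\rmi N-G_e^\circ)^{-1}$, which has norm at most $1/N$. Moreover $(G_e')^{-1}=(G_e^\circ)^{-1}-\rmi/N$ and $\|G_e^\circ\|\leq N$, which imply $\tr Y\leq4\tr\Im G_e'$. Now $G'$ is the conditional expectation of $G$ given the previous phases. The conditional variance of the increment is thus at most the conditional expectation of
\[
z_e:=\frac{C}{N\eta_e^2}\Im(G_{xx}+G_{yy}).
\]
By the choice of colouring, $\sum_ez_e\leq C\eta^{-1}\tr\Im G$.

We use two inequalities from \cite{Bu}. The $L^{2q}$ norm of a martingale starting at zero is at most a constant times the sum of the $L^{2q}$ norms of its largest increment and of the square root of its total conditional variance. Also, for non-negative $z_i$ and a filtration $(\mathcal F_i)$, $\|\sum\E[z_i|\mathcal F_i]\|_{L^q}\leq C_q\|\sum z_i\|_{L^q}$. Together they give
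\[
\|\mathcal Z-\E\mathcal Z\|_{L^{2q}}\leq C_q\big(\eta^{-1/2}\|\tr\Im G\|_{L^q}^{1/2}+\eta^{-1}\big).
\]
Taking first $\mathcal Z=\tr G$, whose mean is $\Ord(N)$, we obtain $\|\tr\Im G\|_{L^{2q}}\leq C_qN$. For general $\mathcal Z$ the right side is then at most $C_q(N/\eta)^{1/2}$. Since $\E\mathcal Z=\sum_{x\in\mathcal V}\varphi(\bar G_{xx})$, the lemma follows. \hfill$\Box$

\section{Appendix: Proof of lemma \ref{lem:compare}}\label{app:compare}

\emph{Truncation.} For a real unit vector $q$, the function $q^T\Lambda q$ is holomorphic in the variables $\rme^{\rmi\kappa_e}$ in the polydisc, with non-negative imaginary part and real boundary values. Its value at the origin is $\rmi q^TVq$. Applying the mean value property to $\exp(\rmi yq^T\Lambda q)$, $y>0$, shows that it has a centred Cauchy law with width in $[\delta/2,1]$. In particular $\Prob(\|\Lambda\|_{\rm HS}>R/2)\leq C/R$.

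The same Cauchy law holds for the Schur complement $\Lambda_2$ of $\Lambda+B$ onto the ends of $e_0$, because $B$ vanishes there. In the basis $q_\pm$ of \eqref{eq:Me}, the matrix $M_{e_0}(\kappa)/N$ is diagonal. If $\kappa\notin I_R$, one entry has modulus at least $R$ and the other at most $1/R$. A root outside $I_R$ therefore requires $\|\Lambda_2\|>R^{1/4}$ or $\min_\pm|q_\pm^T\Lambda_2q_\pm|\leq3R^{-1/2}$. Hence replacing $\Phi$ by $\Phi_R$ changes $F$ by $\Ord(R^{-1/4})$. By proposition \ref{prop:smooth}, adding $B'$ costs a further $\Ord_\prec(R^{-20})$.

For real symmetric $Y$ define
\[
\Psi(Y):=\chi(\|Y^{-1}\|_{\rm HS}/R)\,\E_{B'}\Phi_R(B+B'-Y^{-1}),
\]
with $\Psi=0$ at singular $Y$. Its derivatives of order at most three are $\Ord(R^C)$, and
\[
F(B)=\E\,\Psi(G(0)_{UU})+\Ord(R^{-1/4}).
\]

\emph{Moving off the real axis.} Let $\eta_1=1/(NR)$ and $\eta_0=R^{-C'}/N$. An admissible matrix has an eigenvalue in $[-\eta_1,\eta_1]$ with probability at most $2\eta_1\E\tr\Im G(\rmi\eta_1)\leq C/R$. If it has none, the spectral theorem and \eqref{eq:apriori} give
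\[
\|G(0)_{UU}-\Re G(\rmi\eta_0)_{UU}\|\leq2(\eta_0/\eta_1)^2\tr\Im G(\rmi\eta_1)_{UU}\prec R^{3-2C'}.
\]
For large fixed $C'$ we may thus, in any admissible model, replace $\E\Psi(G(0)_{UU})$ by
\begin{equation}\label{eq:test}
\E\,\Psi(\Re G(\rmi\eta_0)_{UU})
\end{equation}
at a cost $\Ord(1/R)$.

\emph{The bonds to be replaced.} Form $\Gamma_2$ by selecting, independently with probability $N^{-\tau}$, each bond of $\Gamma_0$ which does not touch $U$. Let $\Gamma_1$ be $\Gamma$ without $\Gamma_2\cup\cS\cup\{e_0\}$. Let $\Gamma_3$ consist of the bonds of $\Gamma_2$ with $|\sin\kappa_e|>N^{-2\tau}$, and let $A_3$ be its adjacency matrix. Put
\[
p_3=pN^{-\tau}\Prob(|\sin\kappa|>N^{-2\tau}),\qquad X_0=\frac1N\sum_{e\in\Gamma_2\setminus\Gamma_3}M_e(\kappa_e).
\]
It is overwhelmingly likely that $\Gamma_1$ has valencies at least $\delta N/2$. By \eqref{eq:wc},
\begin{equation}\label{eq:A3}
\|A_3-p_3J\|\prec N^{1-\delta-\tau}+N^{1/2}\leq Cp_3N^{1-\delta}.
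\end{equation}
Furthermore $\sum_x\min\{1,\|X_0\delta_x\|\}\leq2\sum_{e\in\Gamma_2}\min\{1,\|M_e\|/N\}$. The right side is a sum of independent bounded variables, with mean $\Ord(N^{1-\tau}\log N)$. So it is overwhelmingly likely that only ${\rm o}(N)$ columns of $X_0$ have norm greater than $1/4$. Finally $\|X_0\|\leq N^{19}$ with probability $1-\Ord(N^{-10})$. We condition on $\Gamma_2$, $\Gamma_3$ and $X_0$ with these properties.

For $e\in\Gamma_3$ the variables $\csc\kappa_e$ and $\cot\kappa_e$ are bounded by $N^{2\tau}$. The symmetries $\kappa\mapsto-\kappa$ and $\kappa\mapsto\kappa+\pi$ show that they are centred and uncorrelated. Their variances $v_1,v_2$ are of order $N^{2\tau}$.

In each of the matrices below, the part which stands for $\Gamma_3$ is overwhelmingly likely to have columns of norm ${\rm o}(1)$. Conditionally on that part the matrix is admissible. By \eqref{eq:apriori}, the entries of $G(\rmi\eta_0)$ are then $\Ord_\prec(R^C)$ and its trace norm is $\Ord_\prec(NR^C)$. On exceptional events we use $\|G\|\leq1/\eta_0$.

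\emph{First replacement.} Following Lindeberg, replace the pairs $(\csc\kappa_e,\cot\kappa_e)$, $e\in\Gamma_3$, one at a time by independent centred Gaussians with variances $v_1,v_2$. Each pair perturbs boundedly many entries by $\Ord_\prec(N^{2\tau-1})$, which preserves the bounds on $G$. Expand to third order about the matrix in which the pair is zero. The first two moments agree, so the total change in \eqref{eq:test} is
\[
\Ord_\prec(N^2N^{3(2\tau-1)}R^C)=\Ord_\prec(N^{-1/4}R^C).
\]

\emph{Second replacement.} The Gaussian matrix so obtained has independent off-diagonal entries with variances $v_1A_3/N^2$. Its diagonal is independent of these, with covariance $v_2(V_3+A_3)/N^2$, where $V_3$ is the diagonal matrix of valencies in $\Gamma_3$. We compare it with $\sqrt tW-\xi-X_1$, where
\[
t=v_1p_3/N,\qquad\Var\xi=v_2p_3/N^2,
\]
and $X_1$ is an independent diagonal Gaussian matrix with covariance $v_2V_3/N^2$. By \eqref{eq:A3}, the two arrays of off-diagonal variances differ by a matrix $\Delta$ with $\|\Delta\|\prec tN^{-\delta}$. The same is true of the two covariance matrices of the diagonal.

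Interpolate linearly between the covariances. By Gaussian integration by parts, the derivative of \eqref{eq:test} involves the sums $\sum\Delta_{xy}\partial^2/\partial H_{xy}^2$ and $\sum\Delta_{xy}\partial^2/\partial H_{xx}\partial H_{yy}$, with the respective matrices $\Delta$. Differentiating the resolvent, we obtain the real parts of boundedly many expressions
\[
\sum_{x,y}\Delta_{xy}\,a_xa_y'\qquad\mbox{or}\qquad\sum_{x,y}\Delta_{xy}\,a_xG_{xy}a_y',
\]
with $a_x,a_y'\prec R^C$. The first is $\Ord_\prec(R^CN\|\Delta\|)$. The second is a trace, and is $\Ord_\prec(R^C\|G\|_1\|\Delta\|)$. Both are $\Ord_\prec(N^{\tau-\delta}R^C)$.

For small $r$ the two replacements change \eqref{eq:test} by $\Ord(1/R)$. The same comparison for the function $\chi(2\|Y^{-1}\|_{\rm HS}/R)$ gives $\Prob(\|\Lambda^{\rm g}\|_{\rm HS}>R)\leq C/R$, so the cut-off in $\Psi$ can be removed in the final model. We take $X=X_0+X_1$, conditioned on the stated properties, which fail with probability $\Ord(N^{-10})$. \hfill$\Box$

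\section{Appendix: Proof of lemma \ref{lem:gauss}}\label{app:gauss}

Closely related results on eigenvectors appear in \cite{BHY,Ben,ALM}. We need a power-law error for a discontinuous observable, and give a direct argument. As in \cite{ALM}, the Gaussian matrix is added in two stages. We use the following special case of theorem 2.1 and proposition 2.2 of \cite{BHY}.

\begin{theorem}\label{thm:BHY}
Let $H_0$ be a real symmetric matrix with $\|H_0\|\leq N^C$ and resolvent $G_0$. Suppose that $m_0=N^{-1}\tr G_0$ satisfies $c\leq\Im m_0\leq C$ on $\Dom_\epsilon$. Let $N^{-1+2\epsilon}\leq s\leq N^{-\epsilon}$. Let $m(z)$ be the solution in the upper half-plane of $m=m_0(z+sm)$, and put $w(z)=z+sm(z)$. Then, uniformly for $z\in\Dom_\epsilon$ with $|z|\leq1/2$, we have $\Im m\asymp1$, $|m|\leq C\log N$ and, for any fixed real unit vector $q$,
\[
q^T(H_0+\sqrt sW-z)^{-1}q-q^TG_0(w(z))q\prec\frac{\Im q^TG_0(w(z))q}{\sqrt{N\Im z}}.
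\]
\end{theorem}

Put $t_2=N^{-1+2\tau/3}$ and $t_1=t-t_2$. With independent GOE matrices $W_1,W_2$, let
\[
H_0=H-\tilde B,\qquad H_1=H_0+\sqrt{t_1}W_1,\qquad H_2=H_1+\sqrt{t_2}W_2.
\]
Denote their resolvents by $G_i$, and put $m_i=N^{-1}\tr G_i$. Except with probability $\Ord(N^{-10})$, their norms are at most $N^{21}$. Given the Gaussian matrices, each is overwhelmingly likely to be admissible. Define
\[
m_*=-N^{-1}\tr(X+\rmi V)^{-1},\qquad w_*=t_1m_*.
\]
By \eqref{eq:lower}, $\Im m_*\asymp|m_*|\asymp1$. As $\tilde B$ has bounded rank, lemma \ref{lem:conc} gives
\begin{equation}\label{eq:m}
m_i(z)=m_*+\Ord_\prec\big((N\Im z)^{-1/2}+|z|+\sqrt t\big).
\end{equation}
Together with \eqref{eq:lower}, that lemma also verifies the hypothesis of theorem \ref{thm:BHY} for $H_0$ and $H_1$. All these estimates hold simultaneously in $z$, by passing to a fine net.

\emph{The first stage.} Apply theorem \ref{thm:BHY} with $s=t_1$. For $|z|\leq N^{-1+4\tau/5}$, \eqref{eq:m} gives $w(z)-w_*\prec tN^{-\tau/5}$. At both $w(z)$ and $w_*$ we have $\|G_0\delta_u\|^2\prec1/t$, by \eqref{eq:apriori}. The resolvent identity and polarisation yield
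\begin{equation}\label{eq:G1}
G_1(z)_{UU}=G_0(w_*)_{UU}+\Ord_\prec\big(N^{-\tau/5}+(N\Im z)^{-1/2}\big).
\end{equation}
Note that $\Im G_0(w_*)_{UU}=Q$.

Let $(\lambda_n,\phi_n)$ be the eigenvalues and unit eigenvectors of $H_1$. Fix $u,v\in U$, and put
\[
d_n=N\phi_n(u)\phi_n(v)-Q_{uv}/\Im m_*.
\]
By \eqref{eq:apriori}, $d_n\prec1$ when $|\lambda_n|\leq1$, and $\sum_n|d_n|\prec N$.

Divide $[-N^{-1+7\tau/10},N^{-1+7\tau/10}]$ into intervals $I$ of length $\ell\asymp N^{-1+\tau/10}$. Integrate the imaginary parts of \eqref{eq:m} and \eqref{eq:G1} over $I+\rmi\eta$, with $\eta=N^{-1+\tau/20}$. The Poisson integral of $1_I$ differs from $1_I(\lambda)$ by at most $C\eta/(\eta+{\rm dist}(\lambda,\partial I))$. Summed over the eigenvalues, with weights $1$ or $|d_n|$, this error is $\Ord_\prec(N\eta)$. If $n_I$ is the number of $\lambda_n$ in $I$, we obtain
\begin{equation}\label{eq:blocks}
n_I=\frac{N\ell\,\Im m_*}\pi\big(1+\Ord_\prec(N^{-\tau/40})\big),\qquad\frac1{n_I}\sum_{\lambda_n\in I}d_n\prec N^{-\tau/40}.
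\end{equation}
The first estimate holds for the eigenvalues $\mu_j$ of $H_2$ as well. The standard deviation of $\xi$ is of order $N^{-1+\tau/2}$, which lies between $\ell$ and $t_2$ by powers of $N$. Hence eigenvalues with $|\mu_j|>t_2$ may be neglected, and
\begin{equation}\label{eq:dos}
\frac1N\sum_j\varrho(\mu_j)=\frac{\Im m_*}\pi+\Ord_\prec(N^{-\tau/40}).
\end{equation}
With \eqref{eq:apriori} this proves that $T\prec\|A\|$.

\emph{The second stage.} Condition on an $H_1$ satisfying these estimates. Let $\psi=\sum_nc_n\phi_n$ be a unit eigenvector of $H_2$ whose eigenvalue $\mu$ satisfies $|\mu|\leq t_2$. We have $c_n^2\leq\eta\Im\phi_n^TG_2(\mu+\rmi\eta)\phi_n$. Theorem \ref{thm:BHY}, applied to $H_1$ with $s=t_2$ and $\eta=N^{-1+\epsilon}$, gives
\begin{equation}\label{eq:cn}
c_n^2\prec\frac{t_2}{N(\lambda_n^2+t_2^2)}.
\end{equation}
So the eigenvalues outside the intervals $I$ contribute $\Ord_\prec(N^{-\tau/30})$ to $\sum_nc_n^2d_n$, and each interval contributes $\Ord_\prec(\ell/t_2)$.

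Call $I$ \emph{exceptional} if some eigenvector of $H_2$ has
\[
\Big|\sum_{\lambda_n\in I}c_n^2d_n\Big|>N^{-\tau/50}\sum_{\lambda_n\in I}c_n^2.
\]
To estimate the probability of this, move the eigenvalues of $H_1$ in $I$ to the midpoint of $I$, keeping the $\phi_n$ and $d_n$ fixed. In the basis $(\phi_n)$ this shifts $n_I$ independent Gaussian entries of $H_2$, of variance $2t_2/N$, by at most $\ell$ each. The law of $H_2$ changes in total variation by at most
\[
C\ell\sqrt{n_IN/t_2}\leq CN^{-11\tau/60}.
\]
The new law is invariant under rotations of the span of the $\phi_n$ concerned. For each eigenvector the direction of $(c_n)_{\lambda_n\in I}$ is then uniform on the sphere. The weighted mean of the $d_n$ differs from their plain mean by $\Ord_\prec(n_I^{-1/2})$, so by \eqref{eq:blocks} it is overwhelmingly likely that $I$ is not exceptional.

For the original $H_2$, therefore, $I$ is exceptional with probability $\Ord(N^{-11\tau/60})$. The sum of $\ell/t_2$ over exceptional intervals has mean $\Ord(N^{\tau/30-11\tau/60})=\Ord(N^{-3\tau/20})$. By Markov's inequality, with probability $1-\Ord(N^{-\tau/10})$ all the eigenvectors under consideration satisfy
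\begin{equation}\label{eq:cov}
N\sum_nc_n^2\phi_n(u)\phi_n(v)=\frac{Q_{uv}}{\Im m_*}+\Ord_\prec(N^{-\tau/50})\qquad(u,v\in U).
\end{equation}

\emph{Random signs.} Let $\iota_n=\pm1$ be independent uniform signs. Conjugation by $\sum_n\iota_n\phi_n\phi_n^T$ preserves $H_1$, the law of $W_2$ and the eigenvalues of $H_2$. In the expectation defining $T$ we may thus replace $\sqrt N\psi|_U$ by
\[
\sum_n\iota_ny_n,\qquad y_n:=\sqrt Nc_n\phi_n|_U,
\]
and average first over the signs. The covariance of this sum is the left side of \eqref{eq:cov}. By \eqref{eq:cn} and \eqref{eq:apriori}, $\max\|y_n\|^2\prec N^{-2\tau/3}$ and $\sum\|y_n\|^2\prec1$. The second bound shows that the event on which \eqref{eq:cov} fails contributes $\Ord_\prec(N^{-\tau/10}\|A\|)$ to $T$.

The multivariate Berry--Esseen theorem \cite{Bk} states that a sum of independent centred vectors in fixed dimension, normalised to have unit covariance, gives every convex set its Gaussian probability, up to a constant times the sum of the third absolute moments. If $Q\geq N^{-c}$ with $c$ small, the error here is $\Ord_\prec(N^{c/2-\tau/3})$. We apply this to the intersections of orthants with the sets $\{f^TAf\leq y\}$ and integrate over $y$. Values $y>N^\epsilon\|A\|$ are negligible by Hoeffding's inequality.

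Together with \eqref{eq:cov}, this shows that the average of $\theta_A$ over the signs is $\Theta_A(Q/\Im m_*)+\Ord(N^{-2c}\|A\|)$, if $c$ is small enough in terms of $\tau$. Since $\Theta_A$ is homogeneous of degree one, \eqref{eq:dos} completes the proof. \hfill$\Box$

\end{document}
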